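\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}

\newcommand{\bb}[1]{{\boldsymbol{#1}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bigO}{\mathcal{O}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Renormalized perturbation theory in subexponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the sum of all Feynman graphs of order $L$ in a renormalizable Euclidean quantum field theory in $D$ dimensions can be computed to $L$ binary places in deterministic time $\exp(\bigO(L^{D/(D+1)}\log^2L))$. No positivity is assumed, and subdivergences are allowed. The result covers theories in which all fields are massive, and massless theories with dimensionless couplings, including those with fermions and gauge fields. It holds for analytically regularized correlation functions and for their renormalization by normalization conditions. Consequently, a perturbative prediction with error $\varepsilon$ costs only $\varepsilon^{-o(1)}$ operations, down to the error of optimal truncation. The proof expands each divergent Feynman integral in a geometrically convergent series on a tree of dyadic cubes. It then sums these series over all graphs at once by cutting spacetime along hyperplanes that carry little information.
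\end{abstract}

\section{Introduction}
\subsection{Physical motivation}

Borinsky~\cite{Bor25} argues that predicting a quantity from a law of nature ought to be cheaper than measuring it, and observes that perturbative quantum field theory fails this test. We can make the test quantitative. Averaging repeated measurements reaches an error $\varepsilon$ at a cost of order $\varepsilon^{-2}$. A perturbative prediction with the same error needs about $\log(1/\varepsilon)$ coefficients, each to about $\log(1/\varepsilon)$ digits. An algorithm that is exponential in the order therefore costs a power of $1/\varepsilon$, as the experiment does. So does Monte Carlo integration, however well it scales with the order. To beat every power of $1/\varepsilon$, we need an algorithm that is subexponential in both the order and the number of digits. For realistic theories it must also handle signs and renormalization. This article provides such an algorithm.

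\subsection{Overview of the results}

Fix a theory and a correlation function, and put
\[
\theta=\frac{D}{D+1}.
\]
Theorem~\ref{thm:bare} computes the finite part of the regularized coefficient of order $L$, up to an error $2^{-b}$, in time
\begin{equation}\label{eq:intro}
\exp\left(\bigO\big((L+b)^{\theta}\log^2(L+b)\big)\right).
\end{equation}
It also computes the pole terms. Theorem~\ref{thm:ren} does the same for renormalized coefficients. In four dimensions the exponent is $4/5$. The algorithm is deterministic, and its error bound is rigorous whatever cancellations occur between graphs.

Corollary~\ref{cor:predict} deduces the cost $\varepsilon^{-o(1)}$ for predictions. Proposition~\ref{prop:eth} gives a theory in which, under the exponential time hypothesis, no subexponential algorithm evaluates single diagrams to the same precision.

These are asymptotic results. The constants are large, and we have not implemented the algorithm. We do not obtain polynomial time.

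\subsection{Relation to previous works}

The global tropical sampler of~\cite{Bor25} builds on the Hepp bound~\cite{Panzer}, tropical quadrature~\cite{Bor20} and surface sampling~\cite{Sal25}. It draws one sample in polynomial time, but the bounds proved there on the number of samples are at least exponential in $L$. Moult and Wang~\cite{MW} added annealing and reached 325 loops in three-dimensional $\phi^3$ theory, at an observed polynomial cost. Both methods treat positive, convergent integrands and have statistical errors. Both papers leave subdivergences, fermions and gauge fields open. Balduf and Panzer~\cite{BP} renormalized the tropical theory itself. Individual divergent integrals can be treated by sector decomposition~\cite{BH} or tropical subtraction~\cite{Sal26}, but there are factorially many of them.

In many-body physics, the connected diagrams with given vertex positions can be summed in exponential time~\cite{Rossi,SK}. For convergent fermionic series this leads to a cost polynomial in $1/\varepsilon$~\cite{RPSVW,Chen}. We know of no earlier subexponential bound of the form~\eqref{eq:intro} for continuum theories such as $\phi^4$ theory in four dimensions.

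Several of our tools are borrowed. We pass Taylor expansions along a dyadic tree as in the fast multipole method of Greengard and Rokhlin~\cite{GR}. B\"orm and Hackbusch~\cite{BoH} and Beylkin and Cramer~\cite{BC} used dyadic self-similarity to evaluate and regularize integrals of one singular kernel. Section~\ref{sec:expansion} extends this idea to arbitrarily nested singularities, with bounds uniform in the order. The power counting follows the multiscale method~\cite{GN,FMRS}. The closest algorithmic precedent is Zbarsky's subexponential enumeration of self-avoiding walks~\cite{Zb}. It combines inclusion--exclusion with a pigeonhole choice of sparse cuts of the kind used by Baker~\cite{Baker}. Our cuts must be sparse on all length scales simultaneously, and arbitrarily many propagators may cross them.

\subsection{Plan of the paper}

Section~\ref{sec:pre} defines the class of theories and states the main theorems. Section~\ref{sec:expansion} expands a single Feynman integral. Section~\ref{sec:sum} sums the expansion over all graphs and proves the theorems. Applications and open problems follow in Sections~\ref{sec:app} and~\ref{sec:persp}.

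\subsection{A brief overview of the method}

We locate the vertices of a graph by bisecting spacetime repeatedly. A propagator is Taylor expanded as soon as its endpoints lie in distant cubes. Ultraviolet divergences come from groups of vertices that look the same over many successive bisections, and the sum over such a run is a geometric series. Once these series are summed, only $K\approx L+b$ cubes and a total of $K$ derivatives matter, up to logarithms.

In the sum over all graphs, the lines that leave a cube are indistinguishable. They are described by a local operator, that is, a monomial in the fields and their derivatives. There are only about $\exp(\kappa^\theta)$ such monomials with $\kappa$ derivatives. A typical hyperplane meets cubes whose operators can together be described by about $K^\theta$ bits. We can afford to sum over all these descriptions, and each of them decouples the two sides of the hyperplane.

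\section{Preliminaries}\label{sec:pre}
\subsection{Perturbation theory}

Fix an integer $D\ge1$ and finitely many field components $\phi_a$. Each is bosonic or fermionic and is assigned a dimension $\Delta_a>0$. Derivatives of fields count as further components. We use analytic regularization~\cite{Speer}, with propagators
\begin{equation}\label{eq:prop}
P_{aa'}(x;z)=\int\frac{\dd^Dp}{(2\pi)^D}\,e^{ip\cdot x}\sum\frac{\mathcal N(p)}{(p^2+m^2)^{\nu+z}},
\qquad \deg\mathcal N+D-2\nu\le\Delta_a+\Delta_{a'}.
\end{equation}
The sum is finite, and each summand has its own polynomial $\mathcal N$, mass $m$ and integer $\nu\ge1$. The propagators have the usual graded symmetry and do not connect bosons to fermions. The interaction is $\sum_ig_iW_i$, with finitely many Grassmann-even monomials $W_i$ of dimension at most $D$. We allow $W_i=0$, in which case $g_i$ is an auxiliary parameter. We treat two kinds of theories.
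\begin{itemize}
\item In a \emph{massive} theory, all masses in~\eqref{eq:prop} are positive.
\item In a \emph{massless} theory, all masses vanish, each $\mathcal N$ is homogeneous and gives equality in~\eqref{eq:prop}, and each non-zero $W_i$ has dimension $D$.
\end{itemize}

Fix $n\ge1$ monomials $O_1,\ldots,O_n$ of total dimension $\Delta_O$ and distinct points $x_1,\ldots,x_n\in\Z^D$. The connected correlation function is the formal power series
\begin{equation}\label{eq:corr}
\langle O_1(x_1)\cdots O_n(x_n)\rangle=\sum_{\bb\ell}\frac{\bb g^{\bb\ell}}{\bb\ell!}\sum_G\pm I_G(z),
\qquad
I_G(z)=\int\prod_{e=vw}P_e(x_v-x_w;z)\prod_{v\text{ integrated}}\dd^Dx_v .
\end{equation}
Here $G$ runs over the connected Wick contractions, with their fermionic signs, of the \emph{pinned} vertices $O_i(x_i)$ and $\ell_i$ \emph{integrated} vertices of each type $W_i$. Vertices are normal ordered, so there are no self-contractions. The \emph{order} is $|\bb\ell|$.

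In a massive theory, $I_G(z)$ converges for large $\re z$ and is defined elsewhere by analytic continuation. In a massless theory, we give all propagators a common mass $m$, continue to small $z\neq0$, and let $m\to0$. We will prove that this limit exists, and that $I_G$ is meromorphic at $z=0$ in both cases.

All numerical constants that define the problem are assumed to be computable in polynomial time; algebraic numbers are an example. Time means the number of bit operations. The letter $C$ and the $\bigO$-symbols denote constants that depend only on these fixed data, and $C$ may change from line to line.

\begin{theorem}\label{thm:bare}
Fix a massive or massless theory and a correlation function. There is a deterministic algorithm that takes integers $L,b\ge1$ and $l$, and returns the $z^l$ Laurent coefficients of all terms of order at most $L$ in~\eqref{eq:corr} with absolute error at most $2^{-b}$. With $S=L+b+|l|$, its runtime is
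\begin{equation}\label{eq:time}
\exp\left(\bigO(S^\theta\log^2S)\right).
\end{equation}
\end{theorem}

\subsection{Renormalization}

Let $\bb\lambda$ be a finite list of renormalized parameters. An \emph{observable} is a polynomial in $\bb g$, $\bb\lambda$ and finitely many correlation functions. A \emph{scheme} is a list $\bb R$ of observables, one for each $g_i$, such that $\det(\partial\bb R/\partial\bb g)$ at $\bb g=\bb\lambda=0$ is not identically zero in $z$. The normalization conditions
\begin{equation}\label{eq:scheme}
\bb R(\bb g,\bb\lambda;z)=\bb R(0,0;z)
\end{equation}
then have a unique formal solution $\bb g(\bb\lambda;z)$ without constant term.

\begin{theorem}\label{thm:ren}
Fix a scheme and an observable $\mathcal F$. The Laurent coefficient $[z^l]$ of each term of order at most $L$ in $\bb\lambda$ of the series $\mathcal F(\bb g(\bb\lambda;z),\bb\lambda;z)$ can be computed with error at most $2^{-b}$ in deterministic time~\eqref{eq:time}.
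\end{theorem}

When the $W_i$ include all counterterms allowed by power counting and symmetry, renormalization theory~\cite{Hepp,Speer,EG} supplies normalization conditions for which the correlation functions of the elementary fields have no poles at $z=0$. The case $l=0$ then gives their renormalized coefficients. We need this classical fact only to interpret Theorem~\ref{thm:ren}. The proofs do not use it.

\subsection{Expansion of the propagator}

Put $\rho=400D$. Let $\Omega\subset\CC^D$ be the set of points $\bb n+\zeta$ with $\bb n\in\Z^D$, $\rho<|\bb n|_\infty\le2\rho+1$ and $|\zeta|_\infty\le40$.

\begin{lemma}\label{lem:prop}
For $2z\notin\Z$, a massive propagator $P=P_{aa'}$ is a sum of components $P^{k,s}$, where $k\in\Z$ and $s\in\{0,1\}$, and $P^{k,s}$ is homogeneous in $x$ of degree $k+2sz$. Only $k\ge-\Delta_a-\Delta_{a'}$ occurs, and only $k\ge0$ if $s=0$. For $x\in\Omega$ and $\xi\ge1$,
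\[
|P^{k,s}(x;z)|\le C_z2^{-|k|},\qquad |P(\xi x;z)|\le C_ze^{-\xi/C}.
\]
Here $C_z$ is locally bounded, and $C_z\le C/|z|$ for $0<|z|\le1/4$.
\end{lemma}
\begin{proof}
Put $\mu=\nu+z-D/2$ and $w=x\cdot x/4$. A summand of~\eqref{eq:prop} is obtained by applying $\mathcal N(-i\partial)/((4\pi)^{D/2}\Gamma(\nu+z))$ to
\begin{equation}\label{eq:bessel}
\int_0^\infty\tau^{\mu-1}e^{-m^2\tau-w/\tau}\,\dd\tau
=\sum_{i\ge0}\frac{(-m^2w)^i}{i!}\Big(\Gamma(-\mu-i)\,w^\mu+\Gamma(\mu-i)\,m^{-2\mu}\Big).
\end{equation}
This is the series of the Bessel function $K_\mu$. Its two parts give the components with $s=1$ and $s=0$. On $\Omega$ we have $|\zeta|_2\le|\bb n|_2/10$, so $\re w$ is bounded below by a positive constant on a neighbourhood of $\Omega$. The coefficients of the series decay faster than exponentially and have at most simple poles at $z=0$. This gives the first bound, and the integral gives the second. Cauchy's estimate controls the derivatives in $\mathcal N(-i\partial)$.
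\end{proof}

\section{A convergent expansion of divergent Feynman integrals}\label{sec:expansion}

Until Section~\ref{sec:limits} the theory is massive. Fix a graph $G$, possibly disconnected, with at most $N$ vertices, where $N\ge2$. It has $E=\bigO(N)$ edges and at most $n$ pinned vertices. Let $I_G^J$ be its integral with all vertices restricted to the cube
\[
\mathcal Q_J=[-2^{J-1},2^{J-1})^D,\qquad J\ge1.
\]
To prepare for the massless case, we let the pinned points be distinct points of $2^{-q}\Z^D$, with $q\ge0$. They lie in a fixed bounded set contained in $\mathcal Q_J$. We say that $z$ is \emph{small} if $0<|z|\le\epsilon_0/N$, where $\epsilon_0$ is a sufficiently small constant.

\subsection{Histories}

The cube $\mathcal Q_J$ is the root \emph{cell} and has level $-J$. Bisecting a cell of level $j$ in all directions gives its $2^D$ children of level $j+1$. At level $j$ we write
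\[
x_v=2^{-j}(\bb n_v+y_v),\qquad y_v\in[0,1)^D,
\]
where $2^{-j}\bb n_v$ is the lowest corner of the cell of $v$. A \emph{step} to the next level replaces $\bb n_v$ with $2\bb n_v+d_v$, for a \emph{digit} $d_v\in\{0,1\}^D$.

Two vertices are \emph{near} at a given level if $|\bb n_v-\bb n_w|_\infty\le\rho$. If they are not near, they are not near at any later level. They \emph{separate} at the first level where they are not near, and there $|\bb n_v-\bb n_w|_\infty\le2\rho+1$. The connected components of the nearness relation at a level are its \emph{clusters}. A cluster of level $j$ is \emph{ripe} if $j\ge q$, or if $j\ge0$ and it has no pinned vertex. A vertex $v$ \emph{stops} at the first level $j_v$ at which it forms a ripe cluster by itself. Its cell at that level is a \emph{leaf}.

The \emph{history} of a configuration of distinct points records the cell of each vertex at each level until it stops. We call these cells \emph{occupied}. The configurations with a given history are exactly those in which each integrated vertex lies in its leaf.

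A step of a cluster is \emph{idle} if it leaves all differences $\bb n_v-\bb n_w$ within the cluster unchanged. Equivalently, $\bb n_v+d_v$ is the same for all its vertices. This is only possible if the cluster is \emph{tight}, which means that its cells have a common corner. A ripe cluster with at least two vertices is \emph{compressible} if it admits an idle step. A history is \emph{reduced} if no ripe cluster makes an idle step.

The possible futures of a ripe cluster depend only on its vertices and the differences $\bb n_v-\bb n_w$. Indeed, other clusters never come near it again, and the digits of its pinned vertices are all zero. Its future consists of some number of idle steps, one non-idle step, and the futures of the resulting clusters. By induction, \emph{every history arises in exactly one way from a reduced history, by inserting a possibly empty run of idle steps at each compressible cluster}.

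\begin{lemma}\label{lem:count}
A reduced history has $\bigO(NJ+q)$ occupied cells and $\bigO(N)$ compressible clusters. Its levels are at most $j_{\max}=q+CN$. The number of reduced histories is at most $(2^J(N+q))^{CN}$.
\end{lemma}
\begin{proof}
We first show that only $\bigO(N)$ cells belong to clusters that make a non-idle step.

Choose a configuration with the given history, and use the maximum norm. Order its points so that each one is as far as possible from its predecessors~\cite{Gonzalez}. Let $r_w$ be this distance for the point $w$, with $r_w=\infty$ for the first point. For any $r>0$, every point is at distance less than $r$ from some $w$ with $r_w\ge r$.

Let $c$ be a cell of level $j$ in a cluster that is not tight. Then two points within distance $\bigO(2^{-j})$ of $c$ are more than $2^{-j}$ apart. If all cells of the cluster touch $c$, take two that do not touch each other. Otherwise take $c$ and the first cell not touching $c$ along a chain of near cells. Apply the property above to these two points with $r=2^{-j-1}$. We obtain two distinct points, and the later one $w$ satisfies $2^{-j-1}\le r_w\le C2^{-j}$ and lies within $C2^{-j}$ of $c$. Each $w$ can arise in this way from only $\bigO(1)$ cells $c$. So there are $\bigO(N)$ such cells.

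A tight cluster has at most $2^D$ cells and is still one cluster after a step. After a non-idle step, either it is no longer tight, or the number of directions in which all $\bb n_v$ agree has dropped. In the first case the same vertex set is never tight again. So each vertex set makes at most $D+1$ non-idle steps as a tight cluster. The vertex sets of clusters are nested or disjoint, so there are fewer than $2N$ of them. This proves the claim, and with it the bound on compressible clusters.

The remaining cells are at most $N$ leaves, at most $NJ$ cells of negative level, and at most $2^Dnq$ cells of levels $0\le j<q$ in tight clusters with a pinned vertex. Only $\bigO(N)$ cells have level at least $q$, which bounds the depth.

To specify a reduced history, first choose the cells of level $0$, in at most $2^{JDN}$ ways. Any later idle step occurs in a cluster with a pinned vertex, whose digit determines the step. So it remains to give the occupied children of $\bigO(N)$ cells, the lengths of $\bigO(N)$ runs of at most $q$ idle steps, and the assignment of vertices to leaves. There are at most $C^N(q+1)^{CN}N!$ choices.
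\end{proof}

\subsection{Summing the idle steps}

Let $A$ be a compressible cluster. If $A$ has no pinned vertex, let $F$ be the set of directions in which all $\bb n_v$ agree, and let $\bb n_v+o_v$ be the lowest common corner of its cells. If $A$ has a pinned vertex $w$, let $F=\emptyset$ and $o_v=\bb n_w-\bb n_v$. In both cases $o_v\in\{0,1\}^D$ vanishes in the directions of $F$, and the idle steps are $d_v=o_v+d$ with $d\in\{0,1\}^F$.

Suppose that $A$ makes $r$ idle steps, followed by a step with digits $d_v$. The old and new local coordinates are related by
\begin{equation}\label{eq:subst}
y_v=o_v+t+h\left(\frac{y_v'+d_v}{2}-o_v\right),\qquad h=2^{-r},\quad t\in T_r=\big(2^{-r}\Z\cap[0,1)\big)^F .
\end{equation}
Each $t\in T_r$ corresponds to exactly one run. For a cluster that is not compressible, we use~\eqref{eq:subst} with $o_v=t=0$ and $h=1$.

\begin{definition}\label{def:term}
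A \emph{term} of $G$ consists of a reduced history and the following choices.
\begin{enumerate}
\item Let $e=vw$ be an edge whose endpoints separate at level $j_e$, and put $x=\bb n_v-\bb n_w+y_v-y_w$ at that level. If $j_e\le0$, take the function $P_e(2^{-j_e}x)$ and set $k_e=s_e=0$. Otherwise choose $(k_e,s_e)$ and take $2^{-j_e(k_e+2s_ez)}P_e^{k_e,s_e}(x)$. Choose a monomial $y_v^\alpha y_w^\beta$ of the Taylor series of this function.
\item Carry each of the two factors to the leaf of its vertex, one level at a time. At each step, substitute~\eqref{eq:subst} and choose a monomial in $y'$, $t$ and $h$. Here $t$ and $h$ are formal variables that belong to the current cluster.
\end{enumerate}
The \emph{value} of the term is the product of the coefficients of all chosen monomials and the following factors.
\begin{enumerate}
\item[3.] Let $y^\alpha$ be the product of the monomials that arrive at the leaf of $v$. An integrated vertex contributes $2^{-Dj_v}\int_{[0,1]^D}y^\alpha\,\dd^Dy$. A pinned vertex contributes the value of $y^\alpha$ at $y=0$.
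\item[4.] Let $t^\gamma h^i$ be the product of the monomials chosen in the variables of a compressible cluster $A$. Let $N_A$ be its number of integrated vertices. The cluster contributes the analytic continuation of
\begin{equation}\label{eq:Lambda}
\Lambda_A=\sum_{r\ge0}2^{-r(\sigma_A+i)}\sum_{t\in T_r}t^\gamma,
\qquad
\sigma_A=DN_A+\sum_{e\subset A}(k_e+2s_ez).
\end{equation}
\end{enumerate}
The \emph{degree} $\kappa$ of the term is $\sum_e|k_e|$ plus the sum of the $y$-degrees of the monomials carried by all half-edges at all levels.
\end{definition}

The factor $2^{-r\sigma_A}$ appears because $r$ idle steps shrink the leaves and the edges inside $A$ by $2^{-r}$. All these edges have $j_e\ge1$, so they carry homogeneous components. For $\gamma=0$ and $i=0$ we get $\Lambda_A=1/(1-2^{|F|-\sigma_A})$. This is a discrete counterpart of the factor $1/\omega$ in the recursion for the Hepp bound~\cite{Panzer,Bor25}.

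Let $U$ be the set of $z$ such that $2^{2sz}$ is not an integer power of $2$ for any $s=1,\ldots,\max(E,1)$. It is the complement of a discrete set, and it contains all small $z$.

\begin{lemma}\label{lem:Lambda}
The factor $\Lambda_A$ is holomorphic on $U$. On compact subsets it is bounded by a polynomial in $\kappa$. For small $z$ we have $|\Lambda_A|\le(2+\kappa)^C/|z|$.
\end{lemma}
\begin{proof}
Faulhaber's formula and the bound $|B_u|\le u!$ on the Bernoulli numbers give a finite expansion
\[
\sum_{t\in T_r}t^\gamma=\sum_{u\ge0}f_u\,2^{r(|F|-u)},\qquad |f_u|\le(|\gamma|+D)^u\le(\kappa+D)^u .
\]
Hence
\begin{equation}\label{eq:rational}
\Lambda_A=\sum_u\frac{f_u}{1-\xi_u},\qquad \xi_u=2^{|F|-\sigma_A-i-u}.
\end{equation}
The exponent of $\xi_u$ is an integer minus $2sz$, where $s=\sum_{e\subset A}s_e$. If $s=0$, then $k_e\ge0$ for all these edges, so $\sigma_A\ge DN_A>|F|$ and $|\xi_u|\le1/2$. If $s\ge1$, then $|1-\xi_u|$ is bounded below on compact subsets of $U$, and is at least $|z|/C$ for small $z$.

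The integrated vertices have dimension at most $D$. So Lemma~\ref{lem:prop} gives $|F|-\re\sigma_A\le\chi$, where $\chi=D+\Delta_O+2E|z|$. Let $r_0$ be minimal with $2^{r_0}\ge2(\kappa+D)$, and write
\[
\frac1{1-\xi_u}=\sum_{r<r_0}\xi_u^r+\frac{\xi_u^{r_0}}{1-\xi_u}.
\]
In~\eqref{eq:rational}, the first part reproduces the summands $r<r_0$ of~\eqref{eq:Lambda}. Their total modulus is at most $r_02^{r_0\chi}$. The second part contributes at most $2^{r_0\chi}\sum_u2^{-u}/|1-\xi_u|$. Finally, $\chi=\bigO(1)$ for small $z$.
\end{proof}

\subsection{Convergence}

\begin{proposition}\label{prop:expansion}
The sum of the values of all terms converges absolutely and locally uniformly on $U$, and it is the analytic continuation of $I_G^J$. For small $z$, the terms of degree $\kappa$ have total modulus at most
\begin{equation}\label{eq:bound}
\left(\frac34\right)^\kappa\left(\frac{2^J(N+q+\kappa)}{|z|}\right)^{CN}2^{(\Delta_O+2E|z|)q}.
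\end{equation}
\end{proposition}
\begin{proof}
Fix a reduced history. We sum the moduli of its terms with the extra weight $(4/3)^\kappa$, omitting the factors $\Lambda_A$ for now.

Consider one coordinate of the right-hand side of~\eqref{eq:subst}. Replace its coefficients by their moduli and set $t=h=1$ and $y'=10$. The result is at most $15/2$, because $o_v$ vanishes in the directions in which $t$ occurs. Now $\frac43\cdot\frac{15}2=10$, and monomials are bounded by $1$ on a leaf. By induction from the leaf upwards, the weighted sum over all ways of carrying $y^\alpha$ to its leaf is at most $10^{|\alpha|}$.

Put $j_e^+=\max(j_e,0)$, and let $\Delta_e$ be the sum of the dimensions of the two fields of $e$. By Lemma~\ref{lem:prop} and Cauchy's estimate, the coefficient of $y_v^\alpha y_w^\beta$ in step~1 is at most
\[
C_z\,2^{-|k_e|}\,20^{-|\alpha|-|\beta|}\,2^{(\Delta_e+2|z|)j_e^+}.
\]
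This is summable against $(4/3)^{|k_e|}10^{|\alpha|+|\beta|}$. The weighted sum is therefore at most $(CC_z)^E$ times
\begin{equation}\label{eq:power}
\prod_{v\text{ integrated}}2^{-Dj_v}\prod_e2^{(\Delta_e+2|z|)j_e^+}\;\le\;2^{(\Delta_O+2E|z|)j_{\max}}.
\end{equation}
For this inequality, distribute $\Delta_e$ over the two endpoints of $e$. Then use that $j_e^+\le j_v\le j_{\max}$ at each endpoint $v$, and that integrated vertices have dimension at most $D$. Lemmas~\ref{lem:count} and~\ref{lem:Lambda} now give~\eqref{eq:bound} and the locally uniform convergence.

For large $\re z$, the degrees of all propagator components have non-negative real part. Then $\re\sigma_A\ge|F|+1$, and the series~\eqref{eq:Lambda} converges absolutely, with the sum of its moduli at most $2$. Split $I_G^J$ according to the history and expand the propagators. The estimate above shows that the resulting sum over all histories converges absolutely. Grouping the histories by their reduced history gives the sum of all terms. Since $U$ is connected, the proposition follows.
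\end{proof}

\subsection{Infinite volume and zero mass}\label{sec:limits}

In a massless theory, write $I_G^{(m)}$ for the infinite-volume integral with the common auxiliary mass $m$. Scaling gives
\begin{equation}\label{eq:scaling}
I_G^{(m)}(x_1,\ldots,x_n)=m^{\Delta_O-2Ez}\,I_G^{(1)}(mx_1,\ldots,mx_n).
\end{equation}
For $m=2^{-q}$, the pinned points on the right lie in $2^{-q}\Z^D$.

\begin{proposition}\label{prop:limits}
Let $G$ be connected and contain the $n$ pinned vertices, and let $z$ be small. In a massive theory,
\begin{equation}\label{eq:volume}
|I_G-I_G^J|\le\big((N+q)/|z|\big)^{CN}\,2^{Cq}\,e^{-2^J/(CN)}.
\end{equation}
In a massless theory, $I_G=\lim_{m\to0}I_G^{(m)}$ exists, and
\begin{equation}\label{eq:mass}
|I_G-I_G^{(2^{-q})}|\le(N/|z|)^{CN}\,2^{-q/C}.
\end{equation}
In both cases the integrals in~\eqref{eq:corr} are holomorphic for small $z$ and satisfy $|I_G|\le(N/|z|)^{CN}$. In particular, they are meromorphic at $0$.
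\end{proposition}
\begin{proof}
Inserting idle steps does not change the cells of level $0$. So $I_G^{J+1}-I_G^J$ is the sum of those terms of $I_G^{J+1}$ in which some vertex lies outside $\mathcal Q_J$. As $G$ is connected, such a term has an edge with $2^{-j_e}\ge2^J/(CN)$ whenever $2^J/N$ exceeds a constant. The second bound of Lemma~\ref{lem:prop} then improves~\eqref{eq:bound} by a factor $Ce^{-2^J/(CN)}$. Summing over $\kappa$ and $J$ gives~\eqref{eq:volume}. The convergence is also locally uniform on $U$, so the limit is the analytic continuation of the infinite-volume integral.

For the massless case let $m=2^{-q}$ and $m/2\le m'\le m$. Rescale $I_G^{(m)}-I_G^{(m')}$ by $m$ as in~\eqref{eq:scaling}, and telescope over the edges. This gives $E$ integrals with masses in $[1/2,1]$. In each of them, one edge $e_*$ carries a difference of two propagators. The leading part of~\eqref{eq:bessel} with $s=1$ does not depend on the mass and cancels. So the components of $e_*$ satisfy
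\[
k_{e_*}\ge-\Delta_{e_*}+\delta,\qquad\text{where }\delta=\min(1,\min_a\Delta_a).
\]
Take a shortest path $e_1,\ldots,e_r=e_*$ that starts at a pinned vertex. Its intermediate vertices are integrated. In~\eqref{eq:power}, we gain a factor $2^{-\delta(j_{\max}-j_{e_1}^+)}$ at the pinned vertex, a factor $2^{-\delta|j_{e_i}^+-j_{e_{i+1}}^+|}$ at each intermediate vertex, and a factor $2^{-\delta j_{e_*}^+}$ at $e_*$. Their product is at most $2^{-\delta q}$. Sum over $\kappa$ and $J$ as before and restore the prefactor of~\eqref{eq:scaling}. This gives
\[
|I_G^{(m)}-I_G^{(m')}|\le\big((N+q)/|z|\big)^{CN}\,2^{(4E|z|-\delta)q}.
\]
For small $z$ we have $4E|z|\le\delta/2$. Summing over $q$ proves locally uniform convergence and~\eqref{eq:mass}. The last assertion follows from~\eqref{eq:bound}, \eqref{eq:volume} and~\eqref{eq:mass} with $q=0$ and a fixed $J$.
\end{proof}

\section{Global summation}\label{sec:sum}

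Proposition~\ref{prop:expansion} allows us to truncate at a degree that is almost linear in the order and the number of digits. The number of remaining terms is still factorial. We first give a fast algorithm for an abstract class of sums, and then show that the sum over all graphs belongs to this class.

\subsection{Local models}

Here and in Section~\ref{sec:dp} we use all dyadic cells of $\R^D$, and the root is the cell $[0,1)^D$ of level $0$. The \emph{neighbours} of a cell $c$ are the cells whose level differs from that of $c$ by at most one, and whose distance from $c$ is at most a fixed multiple of its side. They include $c$ itself.

\begin{definition}\label{def:local}
A \emph{local model} with cutoff $K\ge2$ consists of the following data.
\begin{enumerate}
\item There is a set of \emph{letters}, which are strings of $\bigO(\log K)$ bits. A \emph{labelling} gives letters to finitely many \emph{occupied} cells. The root is occupied, all other cells of level at most $0$ are empty, and the parent of every other occupied cell is occupied. The letter of $c$ determines an integer \emph{size} $\kappa_c\ge1$.
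\item An occupied cell $c$ has commuting or anticommuting variables $\psi_{c,a,\alpha}$ and $\bar\psi_{c,a,\alpha}$, where $a$ lies in a fixed finite set and $\alpha\in\Z_{\ge0}^D$. Its letter determines an even linear functional $\E_c$ on polynomials in these variables. This functional vanishes on a monomial unless the monomial has at most $K$ factors and their indices satisfy $\sum|\alpha|\le2\kappa_c$.
\item An occupied cell $c$ has a \emph{weight} $w_c$, which is an even polynomial in the variables of its neighbours. It depends only on the level of $c$, the position of $c$ in its parent, and the relative positions and letters of its occupied neighbours.
\end{enumerate}
Coefficients may lie in a fixed finite-dimensional Grassmann algebra over $\CC$. The \emph{value} of the model is
\[
Z=\sum_{\substack{\text{labellings}\\ \sum_c\kappa_c\le K}}\Big(\bigotimes_c\E_c\Big)\prod_cw_c .
\]
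\end{definition}

The monomials excluded in item~2 span an ideal, and we discard them throughout. We call the model \emph{explicit} if the remaining coefficients of the $w_c$ and the values of the $\E_c$ have modulus at most $2^{K^{\bigO(1)}}$, and can be listed to any polynomial number of bits in time $\exp(\bigO(K^\theta\log K))$.

\begin{theorem}\label{thm:local}
The value of an explicit local model can be computed with error at most $2^{-K}$ in time $\exp(\bigO(K^\theta\log K))$.
\end{theorem}

The exponent comes from the following count.

\begin{lemma}\label{lem:monomials}
A cell of size $\kappa\le K$ has at most $\exp(\bigO(\kappa^\theta\log K))$ monomials that are not discarded.
\end{lemma}
\begin{proof}
There are $\bigO(\kappa^\theta)$ variables with $|\alpha|\le\kappa^{1/(D+1)}$, and each has exponent at most $K$. At most $2\kappa^\theta$ factors have a larger index, and there are $K^{\bigO(1)}$ choices for each.
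\end{proof}

\subsection{Subexponential-time summation}\label{sec:dp}

The \emph{halo} of a cell is the closed concentric cube obtained by dilating it by a fixed factor. We choose this factor so large that the centre of each cell lies in the halos of all its neighbours. The halo of a cell is contained in the halo of its parent. Cells of level at least $K$ are always empty.

Let $M$ be the power of two with $4K\le M<8K$. A \emph{$j$-box} $B$ is a product of half-open intervals of length at most $2^{-j}$ with endpoints in $(2^{-j}/M)\Z$. The level $j$ is part of the data of $B$. A cell is \emph{visible} from $B$ if it has level at least $j-1$ and its halo meets the closure of $B$. A visible cell is \emph{inner} if its halo lies in the interior of $B$. Otherwise its halo meets a face of $B$, and it is a \emph{boundary cell}. Inner cells have level greater than $j$. The box \emph{owns} the cells of level at least $j$ whose centres lie in $B$.

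These definitions have two consequences. The weight of an owned cell involves only visible cells. Conversely, every weight that involves an inner cell belongs to an owned cell.

For an assignment $\tau$ of letters to boundary cells, define the \emph{table entry}
\begin{equation}\label{eq:table}
\mathcal T_B(\tau)=\sum_\sigma X^{\operatorname{size}(\sigma)}\Big(\bigotimes_{c\text{ inner}}\E_c\Big)\prod_{c\text{ owned}}w_c .
\end{equation}
Here $\sigma$ runs over the assignments to inner cells for which $\sigma\cup\tau$ has total size at most $K$ and obeys the rules for labellings among the visible cells. Empty cells contribute no factor. The entry is a polynomial in the formal variable $X$ and the variables of the boundary cells.

The \emph{cost} of a closed face or cross-section of $B$ is $\sum\kappa_c^\theta$, summed over the occupied visible cells whose halos meet it. Suppose that $B$ has a side $[a_-,a_+)$ longer than $2^{-j-1}$. The \emph{candidate cuts} are the $M/4$ cross-sections perpendicular to this side at the points
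\[
a\in(2^{-j}/M)\Z,\qquad a_-+2^{-j-2}<a\le a_-+2^{-j-1}.
\]

\begin{lemma}\label{lem:cut}
There is a threshold $Q=\bigO(K^\theta)$ with the following property. If the visible cells have total size at most $K$, then some candidate cut has cost at most $Q$.
\end{lemma}
\begin{proof}
For $i\ge-1$, the halo of a cell of level $j+i$ meets a fraction $\bigO(2^{-i}+1/M)$ of the candidates. There are $\bigO(2^{iD})$ visible cells of this level. By H\"older's inequality, their values $\kappa_c^\theta$ add up to $\bigO(2^{iD(1-\theta)}K^\theta)$. Since $D(1-\theta)=\theta<1$, the average cost of a candidate is
\[
\bigO\Big(K^\theta\sum_{i\ge-1}2^{-i(1-\theta)}+\frac KM\Big)=\bigO(K^\theta).\qedhere
\]
\end{proof}

Call a face or a cut \emph{cheap} if its cost is at most $Q$. We store $\mathcal T_B(\tau)$ only when all $2D$ faces of $B$ are cheap.

Suppose that a cut divides $B$ into $B'$ and $B''$. We define the \emph{gluing} $\mathcal T_{B'}*\mathcal T_{B''}$ as follows. Multiply entries whose letters agree on their common cells. Apply $\E_c$ to the cells that are inner for $B$ but for neither part, and sum over their letters subject to the cut being cheap. Drop the contributions whose total size exceeds $K$; this size can be read from the letters and the power of $X$. By the two consequences above, the result is the part of~\eqref{eq:table} in which the cut is cheap. A part of a cheap face is cheap, so gluing uses only stored entries.

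\begin{algorithm}[Computing a table]\label{algo:table}\mbox{}

\textbf{Input:} A $j$-box $B$, and the tables of all $(j+1)$-boxes and of all $j$-boxes of smaller volume.

\textbf{Output:} The stored entries of $\mathcal T_B$.
\begin{enumerate}
\item If $j=K$, every admissible entry is $1$.
\item Otherwise, if all sides of $B$ have length at most $2^{-j-1}$, start from the table of $B$ as a $(j+1)$-box. For each admissible choice of letters on the visible cells of level $j-1$, multiply by the weights of the owned cells of level $j$. Drop the contributions of total size greater than $K$.
\item Otherwise choose a side $[a_-,a_+)$ longer than $2^{-j-1}$. Write $\mathcal T_{[a',a)}$ for the table of the slab between $a'$ and $a$. For the candidate cuts $a$ in increasing order, compute
\[
\mathcal T^*_a=\mathcal T_{[a_-,a)}-\sum_{a'<a}\mathcal T^*_{a'}*\mathcal T_{[a',a)},
\]
where $a'$ also runs over candidates. Return $\sum_a\mathcal T^*_a*\mathcal T_{[a,a_+)}$.
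\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
In step~1 there are no occupied inner or owned cells. In step~2 the two boxes have the same inner cells, all of level greater than $j+1$. So the new weights do not involve inner cells. Also, cheap faces remain cheap when $j$ is raised. For step~3, sort the contributions to $\mathcal T_{[a_-,a)}$ by their first cheap candidate. By induction, $\mathcal T^*_a$ consists of those for which no candidate before $a$ is cheap. Hence $\mathcal T^*_a*\mathcal T_{[a,a_+)}$ is the part of $\mathcal T_B$ in which $a$ is the first cheap candidate. By Lemma~\ref{lem:cut}, these parts add up to $\mathcal T_B$. This proves that Algorithm~\ref{algo:table} is correct.

Take a box of fixed negative level whose interior contains the halo of the root. Its entry with empty boundary cells, evaluated at $X=1$, is $Z$. It contains $K^{\bigO(1)}$ boxes with $j\le1$. For $j\ge2$, tables are invariant under translation by $2^{1-j}\Z^D$, which leaves $\bigO(M^{2D})$ boxes for each $j\le K$. So we need only $K^{\bigO(1)}$ tables.

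In a stored entry, the occupied boundary cells satisfy $\sum\kappa_c^\theta\le2DQ$. The parent of a boundary cell of level at least $j$ is again a boundary cell. So these cells form a forest of bounded degree with at most $2DQ$ nodes, rooted among $\bigO(1)$ cells of level $j-1$. There are $\exp(\bigO(Q\log K))$ such forests with letters. By Lemma~\ref{lem:monomials}, the same bound holds for the number of monomials in an entry. Each step of the algorithm takes a number of operations polynomial in these counts.

Finally, $Z$ and all table coefficients are sums of at most $2^{K^{\bigO(1)}}$ products of at most $2K$ local numbers. Round these numbers once, in a translation-invariant way, to a sufficiently large polynomial number of bits. This changes $Z$ by at most $2^{-K}$. The algorithm can then run in exact arithmetic on numbers of polynomial length.
\end{proof}

\subsection{The sum over all graphs as a local model}

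We return to the setting of Section~\ref{sec:expansion}. Fix $\bb\ell$ and any subset of the pinned vertices, with at least one and at most $N$ vertices in total. Let
\[
Z^J_{\bb\ell}=\frac1{\bb\ell!}\sum_G\pm I_G^J
\]
be the sum over \emph{all} their Wick contractions. Define the size of a term as its degree plus its number of occupied cells.

\begin{proposition}\label{prop:model}
Let $K\ge CN$, and let $z$ be small and computable to any number of bits in polynomial time. Suppose that $2^J$, $q$ and $1/|z|$ are at most $K^{\bigO(1)}$. Then the part of $Z^J_{\bb\ell}$ given by the terms of size at most $K$ is the value of an explicit local model.
\end{proposition}
\begin{proof}
We identify $\mathcal Q_J$ with the root, but keep the level numbering of Section~\ref{sec:expansion}. We assign an edge to the lexicographically first of the two cells in which its endpoints separate.

\emph{Letters.} The letter of a cell $c$ records:
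\begin{enumerate}
\item[(a)] the number of vertices of each type in $c$, where each pinned vertex is a type of its own;
\item[(b)] the total $y$-degree of the monomials carried by half-edges at $c$;
\item[(c)] the total exponents of $t$ and $h$ chosen in the step from the parent of $c$ to $c$;
\item[(d)] the sums of $k_e$, $s_e$ and $|k_e|$ over the edges assigned to $c$;
\item[(e)] the sums of $k_e$ and $s_e$ over the edges assigned to proper descendants of $c$.
\end{enumerate}
These are $\bigO(1)$ integers of modulus at most $K$. The size $\kappa_c$ is $1$ plus entry~(b) plus the sum of $|k_e|$ in~(d).

\emph{Constraints.} The neighbours of a cell show whether its cluster is tight. If it is, they show the whole cluster and its children. So the following conditions can be imposed by indicator factors in the weights. The root contains the prescribed vertices, and each occupied cell contains at least one. A ripe cluster with one vertex is a leaf and has no children. Every other cell distributes its vertices among its children, and pinned vertices follow their digits. No ripe cluster makes an idle step. Entry~(e) is the sum of the corresponding entries (d) and~(e) of the children.

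The entries~(a) then describe a reduced history up to permutations of integrated vertices of the same type. Different vertices have different leaves, so each description corresponds to exactly $\bb\ell!$ histories. These contribute equally to the sum over all Wick contractions, which cancels the prefactor $1/\bb\ell!$.

\emph{Weights.} Give $\psi_{c,a,\alpha}$ and $\bar\psi_{c,a,\alpha}$ the parity of $\phi_a$, and put $\Phi_{c,a}(y)=\sum_\alpha\psi_{c,a,\alpha}y^\alpha$. A leaf $c$ of level $j$ receives the factor
\[
2^{-Dj}\int_{[0,1]^D}W_i(\Phi_c(y))\,\dd^Dy\qquad\text{or}\qquad O_i(\Phi_c(0)),
\]
according to its vertex. An odd $O_i$ is first multiplied by an auxiliary Grassmann constant.

Let $c$ have the parent $p$, and write the substitution~\eqref{eq:subst} as $y^\alpha=\sum_\beta Y_{\alpha\beta}(t,h)\,y'^\beta$. The cell $c$ receives the coefficient prescribed by~(c) of
\begin{equation}\label{eq:transport}
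\exp\Big(\sum_{a,\alpha,\beta}Y_{\alpha\beta}(t,h)\,\psi_{p,a,\alpha}\,\bar\psi_{c,a,\beta}\Big).
\end{equation}
Let $c'$ run over the lexicographically later occupied cells of the same level that are not near $c$, but whose parents are near $p$. Let $H^{c',k,s}_{a\alpha,a'\beta}$ be the Taylor coefficient from step~1 of Definition~\ref{def:term} for a propagator $P_{aa'}$ between $c$ and $c'$. The cell $c$ also receives the part prescribed by~(d) of
\begin{equation}\label{eq:cross}
\exp\Big(\sum H^{c',k,s}_{a\alpha,a'\beta}\,\bar\psi_{c',a',\beta}\,\bar\psi_{c,a,\alpha}\Big).
\end{equation}
This part is extracted with three formal variables that mark $k$, $s$ and $|k|$. Lastly, the first cell of a compressible cluster $A$ receives the number $\Lambda_A$. The edges inside $A$ are exactly those assigned to proper descendants of its cells. So $\Lambda_A$ is determined by the entries (a) and~(e) of these cells and the entries~(c) of their children.

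\emph{Functionals.} The functional $\E_c$ keeps only the monomials with at most $K$ factors in which the indices $|\alpha|$ of the $\psi$-factors add up to entry~(b). It moves the $\bar\psi$-factors to the left, replaces them with the left derivatives $\partial/\partial\psi$, and sets $\psi=0$.

\emph{Evaluation.} Apply the functionals level by level, starting with the finest. The factor~\eqref{eq:cross} becomes the operator of Wick's theorem, which contracts fields in $c$ with fields in $c'$ and produces the fermionic signs. The factor~\eqref{eq:transport} becomes a shift operator. It replaces each uncontracted $\psi_{c,a,\beta}$ with $\sum_\alpha Y_{\alpha\beta}\psi_{p,a,\alpha}$. Fields that reach the root are set to zero.

Two distinct vertices separate at exactly one level, and a vertex never separates from itself. So every Wick contraction without self-contractions occurs exactly once, expanded as in Definition~\ref{def:term}. Each term determines its letters, and its size is $\sum_c\kappa_c$. At most $\bigO(N)$ half-edges pass through a cell, so the restriction to $K$ factors removes nothing.

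\emph{Explicitness.} The $Y_{\alpha\beta}$, the leaf integrals and the values of $\E_c$ are elementary, and~\eqref{eq:rational} gives $\Lambda_A$. The coefficients $H$ follow from~\eqref{eq:bessel}. Polynomially many summands suffice there, because all distances are $\bigO(2^J)$. All these numbers have modulus at most $2^{K^{\bigO(1)}}$ and are computable in polynomial time. A weight involves $\bigO(1)$ cells, so Lemma~\ref{lem:monomials} bounds the time needed to expand it.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:bare}]
Put $N=L+n$ and $\eta=\epsilon_0/(2(S+n))$. All $z$ in the annulus $\eta/2\le|z|\le2\eta$ are small. There are at most $S^{C(|\bb\ell|+1)}$ Wick contractions of order $|\bb\ell|\le L$. By Proposition~\ref{prop:limits}, the coefficient of $\bb g^{\bb\ell}$ in~\eqref{eq:corr} is therefore bounded on the annulus by
\begin{equation}\label{eq:size}
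S^{C(|\bb\ell|+1)}.
\end{equation}
We claim that, for any fixed $C_1$, we can evaluate these coefficients at a point of the circle $|z|=\eta$ with error $S^{-C_1S}$ in time~\eqref{eq:time}.

In a massive theory, take $q=0$. In a massless theory, take $q=\lceil C_2S\log S\rceil$ with $C_2$ large. Then \eqref{eq:mass} and~\eqref{eq:scaling} reduce the task to the theory with mass $1$; note that $\bb\ell$ determines $E$. Next choose $J$ so that $2^J$ is a sufficiently large multiple of $S^4$. By~\eqref{eq:volume}, we may restrict all vertices to $\mathcal Q_J$.

By the linked cluster theorem, the connected sums in $\mathcal Q_J$ are coefficients of the logarithm of the generating series of the $Z^J_{\bb\ell}$, where the series includes all subsets of the pinned vertices. Thus they are polynomials in the $Z^J_{\bb\ell}$, and they can be evaluated in polynomial time. Each monomial has total order at most $L$, and at most $n$ of its factors contain pinned vertices. Proposition~\ref{prop:expansion} bounds these factors by $2^{Cq}S^{C(|\bb\ell|+1)}$. Applied with $q=0$, it bounds the other factors by $S^{C(|\bb\ell|+1)}$. Taking the logarithm therefore amplifies errors by at most $S^{\bigO(S)}$.

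Finally let $K=\lceil C_3S\log S\rceil$. By Lemma~\ref{lem:count}, a reduced history has $\bigO(S\log S)$ occupied cells. For large $C_3$, every term of size greater than $K$ has degree greater than $K/2$. By~\eqref{eq:bound}, these terms contribute at most $S^{\bigO(S)}(4/5)^{K/2}$ to $Z^J_{\bb\ell}$, where the implied constant does not depend on $C_3$. This is small enough if $C_3$ is large. Proposition~\ref{prop:model} and Theorem~\ref{thm:local} sum the other terms in time $\exp(\bigO(K^\theta\log K))$. This proves the claim.

Let $f$ be holomorphic and bounded by $Y$ on the annulus. By Cauchy's estimate, the average of $f(z)z^{-l}$ over $M'$ equally spaced points of the circle differs from $[z^l]f$ by $\bigO(Y\eta^{-l}2^{|l|-M'})$. So $M'=\bigO(S\log S)$ points suffice. Errors in the values of $f$ are multiplied by $\eta^{-l}\le S^{\bigO(S)}$, which a large $C_1$ absorbs.
\end{proof}

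\begin{proof}[Proof of Theorem~\ref{thm:ren}]
We may truncate $\bb R$ and $\mathcal F$ at total order $L$ in $(\bb g,\bb\lambda)$. Let $\mathcal J(z)$ be the Jacobian $\partial\bb R/\partial\bb g$ at the origin. Its determinant is a fixed non-zero meromorphic function. After decreasing $\epsilon_0$, it has no small zeros, and $\|\mathcal J^{-1}\|\le|z|^{-C}$. The desired coefficients are polynomials in the entries of $\mathcal J^{-1}$ and the coefficients of $\bb R$ and $\mathcal F$. So they are holomorphic for small $z$ and meromorphic at $0$.

By~\eqref{eq:size}, the coefficients of order $i$ of $\bb R$ and $\mathcal F$ are at most $S^{C(i+1)}$ on the annulus. Hence
\[
\bb g\longmapsto\bb g-\mathcal J^{-1}\big(\bb R(\bb g,\bb\lambda)-\bb R(0,0)\big)
\]
is a contraction with ratio $1/2$ on a polydisc of radius $S^{-\bigO(1)}$, for all $\bb\lambda$ in a smaller polydisc of radius $S^{-\bigO(1)}$. This remains true when the input coefficients are perturbed slightly. By Cauchy's estimate in $\bb\lambda$, the desired coefficients are at most $S^{\bigO(L)}$, and input errors are amplified by at most $S^{\bigO(L)}$. We compute them by iterating this map $L$ times on truncated power series. The claim in the previous proof provides the input, and the same average over the circle extracts $[z^l]$.
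\end{proof}

\section{Some illustrative applications}\label{sec:app}

\subsection{The cost of a prediction}

\begin{corollary}\label{cor:predict}
Let $f_0,f_1,\ldots$ be the renormalized coefficients of an observable, as in Theorem~\ref{thm:ren}, with a single parameter $\lambda$. Suppose that a function $f$ and a constant $A\ge1$ satisfy
\[
\Big|f(\lambda)-\sum_{i<L}f_i\lambda^i\Big|\le L!\,(A|\lambda|)^L\qquad\text{for all }L\ge1 .
\]
Let $0<A|\lambda|\le1$, and let $\varepsilon<1/10$ be at least twice the minimum over $L$ of the right-hand side. Given the digits of $\lambda$, we can compute $f(\lambda)$ with error $\varepsilon$ in time
\[
\exp\Big(\bigO\big((\log\tfrac1\varepsilon)^\theta(\log\log\tfrac1\varepsilon)^2\big)\Big)=\varepsilon^{-o(1)},
\]
uniformly in $\lambda$.
\end{corollary}
\begin{proof}
The minimum is attained at $L_*=\lfloor1/(A|\lambda|)\rfloor$. For $L\le L_*$, the bound is at most $L!/L^L\le2^{1-L}$. So truncating at $L=\min(L_*,\lceil\log_2(4/\varepsilon)\rceil)$ leaves an error of at most $\varepsilon/2$. Apply Theorem~\ref{thm:ren} with $b=\bigO(\log(1/\varepsilon))$.
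\end{proof}

Remainder bounds of this type are proved for the Schwinger functions of weakly coupled $\phi^4$ theory in two and three dimensions~\cite{EMS,MS}. In four dimensions they are an assumption. If the remainder decays geometrically, the same argument works for every $\varepsilon$.

\subsection{Beta functions and gauge theories}

For massless $\phi^4$ theory in $D=4$, take the interactions $\phi^4$ and $(\partial_\mu\phi)^2$, and require the couplings of the latter to be equal. Require also that the two-point function has its free value at one pair of points, and that the four-point function equals $\lambda$ at one quadruple. At first order, each of these two conditions fixes one of the two remaining couplings, so this is a scheme. The scale derivatives of the two correlation functions are observables, because derivatives of $\phi$ are field components. The Callan--Symanzik equation expresses the beta function and the anomalous dimension through them. So Theorem~\ref{thm:ren} computes the full $L$-loop beta function of this scheme, including all graphs with subdivergences, in time $\exp(\bigO(L^{4/5}\log^2L))$.

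The Feynman rules of massless QED and QCD in a covariant gauge also belong to our class, and Theorem~\ref{thm:bare} applies to them directly. The regulator breaks gauge invariance. To renormalize, one includes all marginal counterterms and fixes the non-invariant ones by Slavnov--Taylor identities~\cite{BRS}. Such an identity, evaluated at fixed points, is a polynomial relation between correlation functions and auxiliary parameters. Theorem~\ref{thm:ren} applies to any selection of these identities and of normalization conditions that fixes the parameters at first order. We do not write out such a selection here.

\subsection{Momentum space}

\begin{proposition}
In a massive theory, Theorems~\ref{thm:bare} and~\ref{thm:ren} also hold if $x_2,\ldots,x_n$ are integrated against plane waves $e^{ip_2\cdot x_2},\ldots,e^{ip_n\cdot x_n}$ with fixed real momenta, provided that $O_2,\ldots,O_n$ have dimension at most $D$.
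\end{proposition}
\begin{proof}
Treat these operators as integrated vertices of new types. Expand each plane wave in the coordinate $y$ of its cell of level $0$, and carry the monomials to the leaf like those of a half-edge. A plane wave is bounded for complex $|y|_\infty\le20$, uniformly in the cell. So the estimates of Section~\ref{sec:expansion} are unchanged.

In the local model, multiply each of these operators by a new bosonic field without propagators. The cells of level $0$ receive the factor $\exp(\sum_\alpha f_\alpha\bar\psi_\alpha)$ in the variables of this field, where the $f_\alpha$ are the Taylor coefficients of the plane wave. These depend on the position of the cell. We record the position in the letters of all cells of level at most $0$, and check it between parent and child. This takes $\bigO(J)=\bigO(\log K)$ bits.
\end{proof}

\subsection{Single diagrams can be harder than their sum}

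Borinsky~\cite{Bor25} notes that, with known methods, one Feynman integral eventually costs more than an estimate of the whole coefficient. If a diagram includes the sum over its internal field labels, a separation of this kind follows from a standard hypothesis. The exponential time hypothesis states that 3-SAT has no algorithm that is subexponential in the number of variables. By~\cite{IPZ}, it then has none that is subexponential in the number of clauses.

\begin{proposition}\label{prop:eth}
Consider three scalar fields of mass $1$ in $D=3$ with the interaction $\phi_1\phi_2\phi_3$. Under the exponential time hypothesis, there is a constant $C$ such that no algorithm evaluates every two-point diagram of order $L$ with error $2^{-CL}$ in time $2^{o(L)}$.
\end{proposition}
\begin{proof}
Take a connected simple cubic graph with $L$ vertices. Cut an edge that lies on a cycle, and attach its ends to $\phi_1(x_1)$ and $\phi_1(x_2)$. The sum over field labels is one third of the number of proper $3$-edge-colourings of the graph. The scalar integral converges by power counting. Restricting the vertices to a unit cube shows that it is at least $2^{-\bigO(L)}$. So the stated precision decides whether a colouring exists. Holyer's reduction~\cite{Holyer} from 3-SAT to $3$-edge-colouring of cubic graphs has size linear in the number of clauses.
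\end{proof}

By Theorem~\ref{thm:bare}, the sum of all these diagrams can be computed to the same precision in time $\exp(\bigO(L^{3/4}\log^2L))$. The hardness here lies in the sum over labels. The proposition says nothing about the scalar integral alone.

\section{Perspectives \& generalizations}\label{sec:persp}

\begin{itemize}
\item We have no lower bound for the full coefficient of a fixed correlation function. The exponent $\theta$ counts monomials in all derivatives of the fields. Counting modulo the free equations of motion suggests the exponent $1-1/D$, but our regulator does not preserve these equations.

\item Lemma~\ref{lem:monomials} needs an integer dimension. The method therefore does not give coefficients in dimensional regularization with minimal subtraction.

\item Theories with both massive and massless fields, such as QED with a massive electron, are not covered. Their infrared finiteness depends on cancellations between graphs and counterterms, whereas Proposition~\ref{prop:limits} treats one graph at a time. Scattering amplitudes in Minkowski kinematics are not covered either.

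\item The constants in the proofs were chosen to shorten the estimates. It remains to be seen whether smaller separation parameters and numerically compressed tables make the method competitive at accessible orders.
\end{itemize}

\end{document}
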